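# Dimension-free long-term concentration and cut-off for locally contracting Markov chains

Claude

*Autonomous unpublished manuscript*

**Abstract.** The concentration inequality of Barbour, Brightwell and Luczak requires bounds on the gradient of $P_sf$ at all times $s$, and applies only while the chain stays in a good set. For contracting chains with local updates we remove both requirements: the gradient of $f$ itself, at the single time of observation, suffices. The constants depend neither on time nor on the size of the system. The mixing window is bounded from every initial state, and we determine exactly which initial states give cut-off. Neither reversibility nor monotonicity is assumed. In particular, Glauber dynamics has cut-off on all bounded-degree graphs under the two-sided Dobrushin condition, including proper colourings with $q>2\Delta$.

## 1. Introduction

For a continuous-time chain with rates $q(x,y)$, generator $\mathcal L$ and semigroup $P_t$, write
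$$\Gamma f(x)=\sum_y q(x,y)\,(f(y)-f(x))^2 .$$

### 1.1 Previous results

**Concentration.** The main theorem of Barbour, Brightwell and Luczak [1, Theorem 3.1; Theorem 2.1 in discrete time] is as follows. Suppose that, on a set $\widehat S$ and for all $s\ge0$, we have $\Gamma(P_sf)\le\alpha(s)$ and the jumps of $P_sf$ are at most $\beta$. Let $A_t$ be the event that the chain stays in $\widehat S$ until time $t$. Then
$$\mathbb P_x\big(|f(X_t)-P_tf(x)|>m,\ A_t\big)\le 2\exp\Big(-\frac{m^2}{2\int_0^t\alpha(s)\,ds+2\beta m/3}\Big).\tag{1}$$

For chains contracting in Wasserstein distance, [1, Theorem 3.3] supplies an $\alpha$ proportional to $\operatorname{Lip}(f)^2$ times the *total* jump rate, which grows with the system. That result continues work of Luczak [8] and Ollivier [10]. Better choices of $\alpha$ need a separate analysis for each $f$. Also, as noted in [1], $\mathbb P(A_t)$ may tend to $0$ as $t\to\infty$.

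Under Dobrushin-type conditions, dimension-free inequalities are known for equilibrium Gibbs measures (Külske [4], Marton [9]). These do not cover the law of $X_t$ or general non-reversible equilibria.

**Cut-off.** In [1], cut-off is proved for two examples. The same authors later treated density dependent processes in fixed dimension [2].

The strongest general criterion I know is due to Pedrotti and Salez [13]: a time-uniform Poincaré inequality for the law of $X_t$ bounds the mixing window. They verify this under positive Bakry–Émery curvature. In their Remark 1 they single out the weaker estimate $\Gamma P_t\le Ce^{-ct}P_t\Gamma$ as a direction for further work.

For spin systems, the following is known.

- Lubetzky and Sly [6] treat general systems on graphs of subexponential growth.
- On arbitrary graphs of maximum degree $\Delta$, they treat the Ising model for $\beta<c/\Delta$, with $c$ a small absolute constant [7].
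- The curvature method [11, 12, 13] covers the hard-core model for $\lambda\Delta\le1$. With a different choice of flip rates, it covers the Ising model for $\Delta(1-e^{-2\beta})e^{2\Delta\beta}\le1$, that is, up to about $\beta=0.28/\Delta$ for large $\Delta$.
- Yang and Sly [14] develop information percolation for the Potts model.

### 1.2 Setting

Let $V$ and $\Sigma$ be finite sets with $|\Sigma|\ge2$. The state space is $\Sigma^V$. There are finitely many *blocks* $e$, each with a non-empty support $B_e\subseteq V$, a rate $r_e>0$ and a Markov kernel on $\Sigma^{B_e}$. At rate $r_e$ the block rings, and its kernel is applied to the coordinates in $B_e$. We assume, for some $k,R\ge1$:

**(A1)** $|B_e|\le k$ for all $e$, and $\sum_{e:\,v\in B_e}r_e\le R$ for all $v$.

Each site $v$ carries a metric $d_v$ on $\Sigma$ whose non-zero values lie in $[1,D]$. Put $d(x,y)=\sum_vd_v(x_v,y_v)$.

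In a *local coupling*, two copies use the same clocks. When $e$ rings, their updates are coupled by a rule that depends only on $e$ and the two restrictions to $B_e$. If these restrictions are equal, they stay equal. Let $\bar{\mathcal L}$ be the generator of the coupling.

Partition $V$ into patches $V_i$ of a common size $N$. Let $\xi(x,y)$ be the vector with entries $\xi_i=\sum_{v\in V_i}d_v(x_v,y_v)$. Inequalities between vectors or matrices are entrywise. We assume, for some $\kappa>0$:

**(A2)** Some local coupling satisfies $\bar{\mathcal L}\xi\le M\xi$, where the matrix $M$ has non-negative off-diagonal entries and all row and column sums at most $-\kappa$.

**(A3)** There is a symmetric non-negative matrix $Q$, with row sums at most $kR$, such that $\sum_{e:\,v,w\in B_e}r_e\le Q_{ij}/N$ for all distinct $v\in V_i$ and $w\in V_j$.

The patches allow two cases to be treated together.

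- *Spatial systems* ($N=1$). Here (A3) follows from (A1), and (A2) is a two-sided Dobrushin condition.
- *Mean-field systems* (one patch). Here (A3) follows from (A1) if the supports and rates are invariant under permutations of $V$. Condition (A2) reads $\bar{\mathcal L}d\le-\kappa d$, which is the contraction hypothesis of [1], for a local coupling.

In all cases the column sums give $\bar{\mathcal L}d\le-\kappa d$, so
$$\mathbb E_{x,y}\,d(X_t,Y_t)\le e^{-\kappa t}d(x,y).\tag{2}$$
Hence the chain converges to a unique stationary law $\pi$.

### 1.3 New results

Theorems 1–3 assume (A1)–(A3).

**Theorem 1 (concentration).** There is a constant $K$, depending only on $k,R,D,\kappa$, such that the following hold for all $f$, $x$ and $t\ge0$.

(a) $\Gamma(P_tf)\le K\kappa e^{-\kappa t}P_t\Gamma f$, and $\operatorname{Var}_xf(X_t)\le K\,\mathbb E_x\Gamma f(X_t)$.

(b) If $f$ is $L$-Lipschitz for $d$, then for all $m,\sigma>0$,
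$$\mathbb P_x\big(|f(X_t)-P_tf(x)|\ge m\big)\le2\exp\Big(-\frac{m^2}{4K\sigma^2+2kDLm/3}\Big)+\mathbb E_x\Big(\frac{\Gamma f(X_t)}{\sigma^2}-1\Big)_+ .$$

The variance and tail bounds also hold under $\pi$.

Thus in (1) one may always take $\alpha(s)=K\kappa e^{-\kappa s}\|\Gamma f\|_\infty$: the hypothesis need only be checked at $s=0$. In (b) there is no event $A_t$. The good set $\{\Gamma f\le\sigma^2\}$ matters only at time $t$.

The key step is a gradient bound that assumes no regularity of $f$.

**Theorem 2 (smoothing).** There is $C_0\ge\kappa$, bounded by a fixed polynomial in $k,R,D,1/\kappa$, such that for all $f$, $x$ and $s\ge1$,
$$\Gamma(P_sf)(x)\le C_0e^{-\kappa s}\operatorname{Var}_xf(X_s).$$

The rate is optimal. For one bit, started at $1$ and reset to $0$ at rate $\kappa=1$, the ratio $\Gamma(P_sf)/\operatorname{Var}f(X_s)$ equals $e^{-s}/(1-e^{-s})$.

Write
$$\delta_x(t)=\|P_t(x,\cdot)-\pi\|_{TV},\qquad t_x(\varepsilon)=\inf\{t\ge0:\delta_x(t)\le\varepsilon\},\qquad H(x)=\sum_v\pi\{y:y_v\ne x_v\}.$$
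As in [1], a sequence of chains has *cut-off on sets $E_n$ with window width 1* if there are times $t_n(x)$ with $\inf_{x\in E_n}t_n(x)\to\infty$, and constants $s(\varepsilon)$, such that for each $\varepsilon>0$, all large $n$ and all $x\in E_n$,
$$\delta_x(t_n(x)-s(\varepsilon))>1-\varepsilon,\qquad\delta_x(t_n(x)+s(\varepsilon))<\varepsilon .$$

**Theorem 3 (cut-off).**

(a) For every $x$ and $0<\varepsilon<1/2$,
$$t_x(\varepsilon)-t_x(1-\varepsilon)\le1+\frac1\kappa\log\frac{C_0}{\kappa\varepsilon^3}.$$

(b) A sequence of chains with the same $k,R,D,\kappa$ has cut-off on $E_n$ with window width 1 if and only if $\inf_{x\in E_n}H(x)\to\infty$.

**Corollary 4.** Fix $\Delta\ge1$ and the model parameters. Take any graphs of maximum degree at most $\Delta$ with $|V|\to\infty$. Heat-bath Glauber dynamics, with rate 1 per site, has cut-off with window width 1 from all initial states for:

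- proper $q$-colourings with $q>2\Delta$;
- the Ising model with bounded fields and couplings $|J_{vw}|\le\beta$ of arbitrary signs, when $\Delta\tanh\beta<1$;
- the Potts model with weight $e^\beta$ per monochromatic edge, when $\Delta\tanh(|\beta|/2)<1$;
- the hard-core model with fugacity $\lambda>0$, when $\lambda(\Delta-1)<1$.

To my knowledge Theorems 1–3 are new, and so is cut-off on general graphs throughout these ranges. Section 6 also treats a supermarket model.

Unlike (1), these theorems use the structure of the chain. Section 7 shows that Wasserstein contraction alone does not suffice. We do not identify the cut-off location.

**Idea of the proof.** As in Bismut's formula, we write each discrete derivative of $P_sf$ as the covariance of $f(X_s)$ with a weight. Our weight includes the conditional probability that the corresponding discrepancy survives to time $s$. Two weights are then correlated only if their discrepancies collide and the first survives. The column sums of $M$ control survival, and the row sums control the number of collisions.

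**Conventions.** In Sections 2 and 3, $C$ denotes a quantity bounded by a fixed polynomial in $k,R,D,1/\kappa$. Averaging the coupling with its mirror image preserves (A2), so we take it to be symmetric in the two copies. For states differing at one site, $\bar{\mathcal L}d\ge-Rd$; hence $\kappa\le R$.

## 2. Two discrepancies

Fix $u>0$. A *record* $\gamma$ is a trajectory of the chain on $[0,u]$, together with the ring times and the blocks that rang. Let $\mathbb Q_a$ be the law of the record started at $a$.

A *companion* of $\gamma$ started at $y$ is a random trajectory with the same rings. At each ring it is updated by the local coupling, conditioned on the update made by $\gamma$. If $\gamma\sim\mathbb Q_a$, then $\gamma$ and its companion form the local coupling from $(a,y)$. Define
$$p(y,\gamma)=\mathbb P\big(\text{the companion started at $y$ differs from $\gamma$ at time $u$}\mid\gamma\big).$$

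**Lemma 5.** Let $(\gamma,\gamma')$ be the local coupling from $(a,a')$. There is a function $\psi:V\to[0,\infty)$, depending on $(a,a')$ only through $\xi(a,a')$, with
$$\sum_v\psi(v)\le Ce^{-\kappa u}d(a,a')^2$$
and the following property. Suppose $a=a'$ on $U\subseteq V$, and $y,y'$ are obtained from $a,a'$ by the same modification on $U$. Then
$$\mathbb E\big[\mathbf 1_{\{\gamma_u\ne\gamma'_u\}}\,|p(y,\gamma)-p(y',\gamma')|\big]\le\sum_{v\in U}\psi(v).$$

*Proof.* **Step 1: reduction to a collision.** Write $X=\gamma$ and $Y=\gamma'$. Let $Z$ be a companion of $\gamma$ started at $y$, conditionally independent of $Y$ given $\gamma$. Then $(X,Y,Z)$ is a Markov chain in which both $(X,Y)$ and $(X,Z)$ move by the local coupling.

Let $\mathcal D_t$ be the set of sites where $X_t\ne Y_t$, and $\mathcal D'_t$ the set where $X_t\ne Z_t$. These sets are initially disjoint. Let $\tau$ be the first ring of a block that meets both, as they stand just before the ring. A block that misses one of the sets leaves it unchanged. Hence the sets stay disjoint before $\tau$.

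For $t<\tau$, let $Z'_t$ equal $Z_t$ on $\mathcal D'_t$ and $Y_t$ elsewhere. Then $Z'_0=y'$. Given $(\gamma,\gamma')$, the process $Z'$ moves as a companion of $\gamma'$ before $\tau$, because:

- on a block missing $\mathcal D'$, we have $Z'=Y$ before and after the update;
- on a block missing $\mathcal D$, we have $(Y,Z')=(X,Z)$ before and after the update.

From $\tau$ on, continue $Z'$ as a companion of $\gamma'$. On $\{\tau>u\}$ we have $Z'_u\ne Y_u$ exactly when $Z_u\ne X_u$. Therefore
$$|p(y,\gamma)-p(y',\gamma')|\le\mathbb P(\tau\le u\mid\gamma,\gamma').$$
It suffices to bound $\mathbb P(\tau\le u,\ X_u\ne Y_u)$.

**Step 2: moments before the collision.** Put $\xi_t=\xi(X_t,Y_t)$, $\eta_t=\xi(X_t,Z_t)$ and $\ell_t=d(X_t,Y_t)$.

A ring of $e$ changes $\ell$ by at most $kD$, and the $i$th entry of $\xi$ by at most $D|B_e\cap V_i|$. It changes neither unless $B_e$ meets $\mathcal D$. By (A1) and (A3),
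$$\sum_{e:\,B_e\cap\mathcal D\ne\emptyset}r_e|B_e\cap V_i|\le\big((RI+Q)\xi\big)_i .$$
Since $\bar{\mathcal L}\ell\le0$, the product rule gives
$$\bar{\mathcal L}(\ell\xi)\le M(\ell\xi)+M'\xi,\qquad M'=kD^2(RI+Q).$$
So the vector $\zeta=(\xi,\ell\xi)$ satisfies
$$\bar{\mathcal L}\zeta\le\widetilde M\zeta,\qquad\widetilde M=\begin{pmatrix}M&0\\M'&M\end{pmatrix}.$$

Let $J_t$ be the total rate of blocks meeting both $\mathcal D_t$ and $\mathcal D'_t$. Add an auxiliary clock of rate $J_t$. Let $\tau'$ be the minimum of $\tau$ and the first ring of this clock, so that $\tau'$ has hazard rate $2J_t$. Before $\tau'$ the two sets are disjoint, so (A3) gives
$$J_t\le N^{-1}\xi_t^{\mathsf T}Q\eta_t .\tag{3}$$

Let $F$ be an entry of $\zeta$ and $F'$ an entry of $\eta$. Apply to $FF'$ the generator of the triple killed at $\tau'$. Write $\Delta F,\Delta F'$ for the increments at a ring.

- A block that does not meet both sets changes at most one factor. It contributes $r_e\mathbb E[F'\Delta F+F\Delta F']$.
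- A block that meets both contributes $-2r_eFF'$, including its share of the auxiliary clock. This is at most $r_e\mathbb E[F'\Delta F+F\Delta F']$, because $\Delta F\ge-F$ and $\Delta F'\ge-F'$.

The total is at most $F'\bar{\mathcal L}F+F\bar{\mathcal L}F'$. Hence $G(t)=\mathbb E[\mathbf 1_{\{\tau'>t\}}\zeta_t\eta_t^{\mathsf T}]$ satisfies $G'\le\widetilde MG+GM^{\mathsf T}$.

The matrices $e^{t\widetilde M}$ and $e^{tM}$ are non-negative, so $G(t)\le e^{t\widetilde M}\zeta_0\,(e^{tM}\eta_0)^{\mathsf T}$. With (3), this gives
$$\mathbb E[\mathbf 1_{\{\tau'>t\}}\ell_tJ_t]\le N^{-1}g_t^{\mathsf T}Qe^{tM}\eta_0,\qquad g_t=\ell_0e^{tM}\xi_0+\int_0^te^{(t-r)M}M'e^{rM}\xi_0\,dr.\tag{4}$$
The column sums of $e^{tM}$ are at most $e^{-\kappa t}$, and $\ell_0\le\ell_0^2$. Thus $\|g_t\|_1\le(1+Ct)e^{-\kappa t}\ell_0^2$.

**Step 3: survival after the collision.** When $\tau'<\infty$ we have $\ell_{\tau'-}\ge1$, so $\ell_{\tau'}\le(1+kD)\ell_{\tau'-}$. The strong Markov property and (2) give
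$$\mathbb P(\tau\le u,\,X_u\ne Y_u)\le\mathbb E\big[\mathbf 1_{\{\tau'\le u\}}e^{-\kappa(u-\tau')}\ell_{\tau'}\big]\le2(1+kD)\int_0^ue^{-\kappa(u-t)}\,\mathbb E[\mathbf 1_{\{\tau'>t\}}\ell_tJ_t]\,dt.$$
The $j$th entry of $\eta_0$ is at most $D|U\cap V_j|$. By (4), the right side is therefore at most $\sum_{v\in U}\psi(v)$, where
$$\psi(v)=\frac{2D(1+kD)}N\int_0^ue^{-\kappa(u-t)}\big(g_t^{\mathsf T}Qe^{tM}\big)_j\,dt\qquad(v\in V_j).$$
The row sums of $Qe^{tM}$ are at most $kRe^{-\kappa t}$. Hence
$$\sum_v\psi(v)\le C\ell_0^2\int_0^ue^{-\kappa(u-t)}(1+Ct)e^{-2\kappa t}\,dt\le Ce^{-\kappa u}\ell_0^2.\qquad\square$$

## 3. Proof of Theorem 2

Write each block kernel as a finite mixture of deterministic maps. This gives finitely many *labels* $z$, each with a support $B_z$, a rate $r_z>0$, and a map $T_z$ that reads and changes only $B_z$. Condition (A1) holds for the labels. With $\nabla_zf=f\circ T_z-f$,
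$$\mathcal Lf=\sum_zr_z\nabla_zf,\qquad\Gamma f=\sum_zr_z(\nabla_zf)^2 .$$

Fix $x$ and $s\ge1$. Put $h=1/(2kR)$ and $u=s-h$. Since $\kappa\le R$, we have $e^{-\kappa u}\le2e^{-\kappa s}$.

### 3.1 Inserting an update at time zero

Let $\omega$ be a Poisson process of labelled points in $(0,h)$, with label $z$ at rate $r_z$. Let $\Phi(\omega)$ be the result of applying the corresponding maps to $x$ in time order. Let $z\omega$ be $\omega$ with a point labelled $z$ inserted before all others.

Join two points if their supports intersect. This splits $\omega$ into components. Define:

- $\mathcal C_z$, the union of the components containing a point whose support meets $B_z$;
- $m_z=|\mathcal C_z|$;
- $U_z$, the union of $B_z$ and the supports of the points of $\mathcal C_z$.

Then $|U_z|\le k(m_z+1)$, and the points whose supports meet $U_z$ are exactly those of $\mathcal C_z$. So $\Phi(z\omega)$ and $\Phi(\omega)$ agree off $U_z$, and their restrictions to $U_z$ are determined by $\mathcal C_z$.

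The exploration of $\mathcal C_z$ is dominated by a Galton–Watson process with Poisson offspring of mean $kRh=1/2$. Hence $\mathbb E(m_z+1)^2$ is bounded by an absolute constant.

Call a function of $\omega$ *admissible* if it is unchanged when the points are moved in time, keeping their order within each component. Maps with disjoint supports commute, so $\Phi(\omega)$ and $\Phi(z\omega)$ are admissible.

At most one component has a first point labelled $z$. If there is one, let $\rho_z(\omega)$ be its size divided by $h$, and let $z^{-1}\omega$ be $\omega$ with that first point deleted. Otherwise put $\rho_z(\omega)=0$.

**Lemma 6.** For admissible $F\ge0$, we have $\mathbb E[\rho_z(\omega)F(\omega)]=r_z\mathbb E F(z\omega)$.

*Proof.* Let $\theta$ be the first time in $\mathcal C_z$, or $h$ if $\mathcal C_z$ is empty. A point labelled $z$ added at time $t$ is first in its component exactly when $t<\theta$. In that case the component has $m_z+1$ points and $F$ takes the value $F(z\omega)$. The Mecke formula [5, Theorem 4.1] therefore gives
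$$\mathbb E[\rho_zF]=r_z\,\mathbb E\Big[\theta\,\frac{m_z+1}h\,F(z\omega)\Big].$$
Membership of $\mathcal C_z$ depends only on the labels. Condition on the labels, on the times outside $\mathcal C_z$, and on the order of the points of $\mathcal C_z$. This fixes $F(z\omega)$. The times in $\mathcal C_z$ are then uniform order statistics, so $\theta$ has conditional mean $h/(m_z+1)$. $\square$

### 3.2 The weights

Given $\omega$, sample $\gamma\sim\mathbb Q_{\Phi(\omega)}$, and let $\gamma^z$ be a companion of $\gamma$ started at $\Phi(z\omega)$. Then $\gamma_u\sim P_s(x,\cdot)$ and $\gamma^z_u\sim P_s(T_zx,\cdot)$. Put $S_z=\{\gamma^z_u\ne\gamma_u\}$ and
$$W_z(\omega,\gamma)=\rho_z(\omega)\,p\big(\Phi(z^{-1}\omega),\gamma\big)-r_z\,p\big(\Phi(z\omega),\gamma\big).$$
The first term is zero if $\rho_z=0$. Each $W_z$ is admissible in $\omega$, and $|W_z|\le\rho_z+r_z$.

Let $F(\omega,\gamma)$ be admissible in $\omega$ and bounded by a polynomial in $|\omega|$. We claim that
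$$\mathbb E[W_zF]=r_z\,\mathbb E\big[\mathbf 1_{S_z}\big(F(z\omega,\gamma^z)-F(\omega,\gamma)\big)\big].\tag{5}$$
The negative terms on the two sides agree by the definition of $p$. For the positive terms we may assume $F\ge0$. Apply Lemma 6 to the admissible function
$$\widetilde F(\omega)=\mathbf 1_{\{\rho_z(\omega)>0\}}\int p\big(\Phi(z^{-1}\omega),\gamma\big)F(\omega,\gamma)\,\mathbb Q_{\Phi(\omega)}(d\gamma).$$
We have $z^{-1}z\omega=\omega$. The coupling is symmetric, so given $\omega$ we may sample $\gamma^z$ first and take $\gamma$ as its companion. Thus $\widetilde F(z\omega)=\mathbb E[\mathbf 1_{S_z}F(z\omega,\gamma^z)\mid\omega]$, which proves (5).

Taking $F=1$ and $F=f(\gamma_u)$ gives
$$\mathbb EW_z=0,\qquad\mathbb E[W_zf(\gamma_u)]=r_z\nabla_zP_sf(x).\tag{6}$$

### 3.3 Near-orthogonality

We show that, for every $z$,
$$\sum_w|\mathbb E[W_zW_w]|\le Ce^{-\kappa u}r_z.\tag{7}$$
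By (5) with $F=W_w$, it suffices to prove
$$\mathbb E\Big[\mathbf 1_{S_z}\sum_w\big|W_w(z\omega,\gamma^z)-W_w(\omega,\gamma)\big|\Big]\le Ce^{-\kappa u}.\tag{8}$$
Call a label $w$ *near* if $B_w$ meets $U_z$, and *far* otherwise. Note that $d(\Phi(\omega),\Phi(z\omega))\le kD(m_z+1)$.

**Near labels.** Their total rate is at most $kR(m_z+1)$. Every point of $\omega$ with a near label lies in $\mathcal C_z$. So the sums of $\rho_w(\omega)$ and of $\rho_w(z\omega)$ over near $w$ are each at most $(m_z+1)/h$. By (2),
$$\mathbb P(S_z\mid\omega)\le kD(m_z+1)e^{-\kappa u}.$$
The near labels therefore contribute at most $Ce^{-\kappa u}\mathbb E(m_z+1)^2\le Ce^{-\kappa u}$ to (8).

**Far labels.** If $w$ is far, then $U_w\cap U_z=\emptyset$ and $\rho_w(z\omega)=\rho_w(\omega)$. The states $a=\Phi(\omega)$ and $a'=\Phi(z\omega)$ agree on $U_w$. The states $\Phi(w\omega)$ and $\Phi(wz\omega)$ arise from them by the same modification on $U_w$. When $\rho_w>0$, so do $\Phi(w^{-1}\omega)$ and $\Phi(w^{-1}z\omega)$.

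Apply Lemma 5, conditionally on $\omega$, to each of the two terms of $W_w$. The far labels contribute at most
$$\mathbb E\sum_{v\notin U_z}\psi(v)\sum_{w:\,v\in U_w}(\rho_w+r_w).\tag{9}$$
Here $\psi$ is determined by $\xi(a,a')$, and hence by $\mathcal C_z$.

Let $n_v$ be the size of the component whose supports cover $v$, or $0$ if there is none. We have $v\in U_w$ exactly when $B_w$ contains $v$ or meets a support of that component. So the inner sum in (9) is at most $n_v/h+R(1+kn_v)$.

The event $\{U_z=U\}$ depends only on the points whose supports meet $U$. Given $\mathcal C_z$, the remaining points therefore form a Poisson process on the labels whose supports miss $U_z$. The Galton–Watson bound gives $\mathbb E[n_v\mid\mathcal C_z]\le C$ for $v\notin U_z$. Thus (9) is at most
$$C\,\mathbb E\sum_v\psi(v)\le Ce^{-\kappa u}\,\mathbb E(m_z+1)^2\le Ce^{-\kappa u}.$$
This proves (8), and hence (7).

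### 3.4 Conclusion

Put $a_z=\nabla_zP_sf(x)$ and $W=\sum_za_zW_z$. By (7) and $2|a_za_w|\le a_z^2+a_w^2$,
$$\mathbb EW^2\le Ce^{-\kappa u}\sum_zr_za_z^2=Ce^{-\kappa u}\,\Gamma(P_sf)(x).$$
By (6), $\Gamma(P_sf)(x)=\operatorname{Cov}(W,f(\gamma_u))$. The Cauchy–Schwarz inequality now proves Theorem 2. $\square$

## 4. Proof of Theorem 1

**Short times.** Let $\Gamma(f,g)=\sum_zr_z\nabla_zf\,\nabla_zg$. At a state $x$, put $a_z=\nabla_zf(x)$ and $b_{zw}=\nabla_wf(T_zx)$. Direct expansion gives
$$\mathcal L\Gamma f-2\Gamma(f,\mathcal Lf)=\sum_{z,w}r_zr_w\big[(b_{zw}-a_z)^2-(a_z-a_w)^2\big].$$
If $B_z\cap B_w=\emptyset$, the maps commute, so $c=b_{zw}-a_w$ is symmetric in $z,w$. The brackets for $(z,w)$ and $(w,z)$ then sum to $2c^2\ge0$. Every other bracket is at least $-2a_z^2-2a_w^2$. By (A1), the whole sum is at least $-4kR\,\Gamma f$.

Differentiating $r\mapsto P_r\Gamma(P_{t-r}f)$ and applying Gronwall's inequality yields
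$$\Gamma(P_tf)\le e^{4kRt}P_t\Gamma f.\tag{10}$$

**All times.** Differentiating $r\mapsto P_r\big((P_{t-r}g)^2\big)$ gives the standard identity
$$\operatorname{Var}_xg(X_t)=\int_0^tP_r\Gamma(P_{t-r}g)(x)\,dr.\tag{11}$$
Take $g=P_sf$ with $s\ge1$. Apply Theorem 2 inside the integral, and use $\mathbb E_x\operatorname{Var}(f(X_{t+s})\mid X_r)\le\operatorname{Var}_xf(X_{t+s})$. This gives
$$\operatorname{Var}_x\big(P_sf(X_t)\big)\le\frac{C_0}\kappa e^{-\kappa s}\operatorname{Var}_xf(X_{t+s}).\tag{12}$$

Let $T=1+\kappa^{-1}\log(2C_0/\kappa)$, so that the factor in (12) is at most $1/2$ when $s=T$. For $t\ge T$, the law of total variance, followed by (11) and (10), gives
$$\operatorname{Var}_xf(X_t)\le2\,\mathbb E_x\operatorname{Var}\big(f(X_t)\mid X_{t-T}\big)\le2Te^{4kRT}P_t\Gamma f(x).$$
For $t\le T$ the final bound follows directly from (11) and (10).

Insert this bound into Theorem 2 for $t\ge1$, and use (10) for $t\le1$. We obtain $\Gamma(P_tf)\le K\kappa e^{-\kappa t}P_t\Gamma f$ with $K=K(k,R,D,\kappa)$. By (11), the variance bound holds with the same $K$. This proves (a).

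**Tails.** Consider the martingale $\mathcal M_r=P_{t-r}f(X_r)-P_tf(x)$, $0\le r\le t$. By (2), its jumps are at most $\beta=kDL$ in absolute value. The Bernstein–Freedman inequality for martingales with bounded jumps ([3]; see [1, Section 3] for the continuous-time argument) states that
$$\mathbb P\big(|\mathcal M_t|\ge m,\ \langle\mathcal M\rangle_t\le v\big)\le2e^{-m^2/(2v+2\beta m/3)}.\tag{13}$$
By (a),
$$\langle\mathcal M\rangle_t=\int_0^t\Gamma(P_{t-r}f)(X_r)\,dr\le\int_0^t\kappa e^{-\kappa(t-r)}\,\mathbb E_x[K\Gamma f(X_t)\mid X_r]\,dr.$$
The weights have total mass at most 1. So Jensen's inequality gives $\mathbb E\phi(\langle\mathcal M\rangle_t)\le\mathbb E\phi(K\Gamma f(X_t))$ for every non-decreasing convex $\phi$. Taking $\phi(y)=(y/(K\sigma^2)-1)_+$ yields
$$\mathbb P\big(\langle\mathcal M\rangle_t>2K\sigma^2\big)\le\mathbb E_x\big(\Gamma f(X_t)/\sigma^2-1\big)_+ .$$
Together with (13) for $v=2K\sigma^2$, this proves (b). Letting $t\to\infty$ gives the statements for $\pi$. $\square$

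## 5. Proof of Theorem 3

A bounded window can be deduced from Theorem 1(a) by the method of [13]. To retain the polynomial constant $C_0$, we argue directly from (12), borrowing from [13] the use of the overlap $\mu\wedge\nu$.

Integrating $(\mu g-\nu g)^2\le2(g-\mu g)^2+2(g-\nu g)^2$ against $\mu\wedge\nu$ gives
$$(1-\|\mu-\nu\|_{TV})(\mu g-\nu g)^2\le2\operatorname{Var}_\mu g+2\operatorname{Var}_\nu g.\tag{14}$$

**(a)** Let $s\ge1$. Choose an indicator $f$ with $P_{t+s}f(x)-\pi f=\delta_x(t+s)$, and put $g=P_sf$. By (12) and its limit as $t\to\infty$, the variance of $g$ is at most $C_0e^{-\kappa s}/(4\kappa)$ under both $P_t(x,\cdot)$ and $\pi$. Hence (14) gives
$$(1-\delta_x(t))\,\delta_x(t+s)^2\le\frac{C_0}\kappa e^{-\kappa s}.$$
Taking $t=t_x(1-\varepsilon)$ proves (a).

**(b)** By (2), $\delta_x(t)\le DH(x)e^{-\kappa t}$. This proves necessity.

For sufficiency, by (a) it is enough to show that for each fixed $T>0$,
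$$\delta_x(T)\ge1-C_T/H(x),\tag{15}$$
where $C_T$ depends only on $T,k,R,D,\kappa$. We can then take $t_n(x)=t_x(1/2)$. Below, $C$ depends only on $k,R,D,\kappa$.

Let $f(y)=|\{v:y_v\ne x_v\}|$, so that $H:=H(x)=\pi f$. We may assume $H>0$. Let $q(y)=\sum_zr_z\mathbf 1_{\{T_zy\ne y\}}$.

*Variance.* The labels whose supports meet $\{v:y_v\ne x_v\}$ have total rate at most $Rf(y)$. The other labels act on $y$ as they do on $x$. Thus
$$q(y)\le q(x)+Rf(y),\qquad\mathcal Lf(y)\ge q(x)-(k+1)Rf(y).$$
Since $\pi\mathcal Lf=0$, we get $q(x)\le CH$. By (2), $P_tf(x)\le(1+D)H$. Therefore $P_tq(x)\le CH$ for all $t$.

As $\Gamma f\le k^2q$, Theorem 1(a) shows that $f$ has variance at most $CH$ under $P_t(x,\cdot)$ and under $\pi$.

*Mean.* We claim that $\mathcal L^jf=\sum_iF_i$, where $F_i$ depends on a set $A_i$ of at most $1+jk$ sites and
$$\max_v\sum_{i:\,v\in A_i}\|F_i\|_\infty\le c_j:=(4kR)^j\,j!.$$
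This is clear for $j=0$. For the induction step, use the terms $r_z\nabla_zF_i$ with $B_z\cap A_i\ne\emptyset$, which depend on $A_i\cup B_z$. Those with $v\in A_i$ contribute at most $2R(1+jk)c_j$. Those with $v\in B_z$ contribute at most $2Rkc_j$. The sum is at most $c_{j+1}$, proving the claim.

It follows that $|\mathcal L^{j+1}f|\le2kc_jq$. So $\varphi(t)=P_tf(x)/H$ satisfies
$$\varphi(0)=0,\qquad|\varphi^{(j+1)}(t)|\le C(4kR)^jj!\quad(j\ge0,\ t\ge0).$$
By Arzelà–Ascoli, the smooth functions on $[0,T+1]$ obeying these conditions form a compact set in the uniform norm. Each is real-analytic and vanishes at $0$, so none is identically $1$ on $[T,T+1]$.

Hence there is $b_T>0$, depending only on $T,k,R,D,\kappa$, such that $|\varphi(t)-1|\ge b_T$ for some $t\in[T,T+1]$. At this $t$, (14) gives
$$(1-\delta_x(t))\,b_T^2H^2\le CH.$$
Since $\delta_x(T)\ge\delta_x(t)$, this proves (15). $\square$

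## 6. Applications

### 6.1 Spin systems

On a graph of maximum degree $\Delta$, resample each site $v$ at rate 1 from a law $p_v(x,\cdot)$ that depends only on the closed neighbourhood of $v$. These laws need not come from a Gibbs measure. Put
$$c_{vw}=\max\{\|p_v(x,\cdot)-p_v(y,\cdot)\|_{TV}:x=y\text{ off }w\}.$$
With the Hamming metric and optimal single-site couplings,
$$\bar{\mathcal L}\xi_v=-\xi_v+\|p_v(x,\cdot)-p_v(y,\cdot)\|_{TV}\le-\xi_v+\sum_wc_{vw}\xi_w.$$
Suppose all row and column sums of $(c_{vw})$ are at most $1-\kappa$. Then (A1)–(A3) hold with $k=R=\Delta+1$ and $D=N=1$. The window is $O\big(\kappa^{-1}\log((\Delta+1)/(\kappa\varepsilon))\big)$, with an absolute implied constant.

*Proof of Corollary 4.* For colourings and the hard-core model, define the update on all of $\Sigma^V$ by the usual rule. For neighbours $v,w$, the standard bounds on $c_{vw}$ in the four models are, respectively,
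$$\frac1{q-\Delta},\qquad\tanh\beta,\qquad\tanh(|\beta|/2),\qquad\frac\lambda{1+\lambda}.$$
All other entries vanish. The stated conditions therefore give (A2).

By stationarity, $\pi(X_v=a)=\mathbb E_\pi p_v(X,a)$. In the first three models $p_v(x,a)$ is uniformly bounded away from 1. In the hard-core model, with $\theta=\lambda/(1+\lambda)$, the same identity gives $\theta(1-\Delta\theta)\le\pi(X_v=1)\le\theta$.

So in every case $H(x)\ge c|V|$ for all $x$, with $c>0$ fixed. Theorem 3(b) applies. $\square$

### 6.2 The supermarket model with finite buffers

There are $n$ queues of capacity $b\ge1$, each served at rate 1. Customers arrive at rate $\lambda n$. Each samples an ordered list of $c$ queues uniformly with replacement, and joins the first shortest one unless it is full.

**Corollary 7.** For any fixed $\lambda>0$, $b$ and $c$, Theorem 1 holds with constants independent of $n$. The vector of all queue lengths has cut-off with window width 1 from all initial states.

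*Proof.* Use one patch, $k=c$ and $R=1+\lambda c$. Then (A1) holds, and (A3) follows by symmetry. Couple two copies by using the same arrivals, lists and service clocks.

Set $w_0=0$ and $w_l-w_{l-1}=R^{b-l}$ for $1\le l\le b$. Use the path metric on $\{0,\dots,b\}$ in which the edge $\{l-1,l\}$ has length $w_l$.

Suppose two states differ only in one queue, of lengths $l-1$ and $l$. They remain of this form until they merge. The level $l$ falls by one at rate 1, where level $0$ means merged. It rises by one at rate at most $\lambda c$, and cannot rise when $l=b$. The drift of the distance is therefore at most
$$-R^{b-l}+\lambda cR^{b-l-1}\mathbf 1_{\{l<b\}}\le-1\le-w_l/w_b.$$
All states are updated by the same maps, so summing along geodesics gives (A2) with $\kappa=1/w_b$.

Balancing up- and down-crossings in equilibrium gives
$$\pi(X_v=a)\le\lambda c\,\pi(X_v=a-1)\quad(a\ge1),\qquad\pi(X_v=1)\ge\lambda\,\pi(X_v=0).$$
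So every marginal probability is bounded away from 1, and $\min_xH(x)$ is of order $n$. Apply Theorems 1 and 3. $\square$

## 7. Contraction alone is not enough

**Proposition 8.** There are finite chains, contracting in Wasserstein distance at rate 1 for an integer-valued metric and with jumps of length at most 3, whose mixing window from a given state is at least of order $\log n$ and which have no cut-off from that state.

*Proof.* For $n\ge2$, take the states $(j,y)\in\mathbb Z^2$ with $j\ge0$ and $j+|y|\le n$. The transitions are:

- $(j,y)\to(j-1,y\pm1)$, each at rate $n^2j/2$;
- $(j,y)\to(j,y-1)$ at rate $y_+$;
- $(j,y)\to(j,y+1)$ at rate $2y_-$.

Use the metric $2|j-j'|+|y-y'|$, and let two copies make each jump together as far as possible. Each unshared jump reduces the distance by at least 1. Such jumps have total rate at least $n^2|j-j'|+|y-y'|$. So the coupling contracts at rate 1. The stationary law is the point mass at $(0,0)$.

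Start at $(n,0)$. The first coordinate reaches $0$ in expected time $O(n^{-2}\log n)$. The other two kinds of jump have total rate at most $2n$, so with high probability none occurs before then. At that moment $y$ is a sum of $n$ fair signs, and is of order $\sqrt n$.

The remaining absorption time is the maximum of $|y|$ independent exponentials. These have rate 1 if $y>0$ and rate 2 if $y<0$. Hence $\delta_{(n,0)}(a\log n)\to1/2$ for every $a\in(1/4,1/2)$. $\square$

The deduction of Theorem 3(a) from Theorem 2 used no locality. So Theorem 2, with constants independent of $n$, fails for these chains.

The variance bound of Theorem 1(a) fails too. By (11) and Gronwall's inequality, as in [13], it would imply (12) with factor $e^{-s/K}$, and hence a bounded window.
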